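\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{url}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{claim}{Claim}
\newtheorem{proposition}{Proposition}
\newcommand{\sub}{\mathrm{sub}}
\newcommand{\ps}{\mathrm{ps}}
\newcommand{\EVAL}{\mathrm{EVAL}}
\newcommand{\BIL}{\mathrm{BIL}}
\newcommand{\DET}{\mathrm{DET}}
\newcommand{\TRI}{\mathrm{TRI}}
\newcommand{\FF}{\mathbb{F}}

\title{Partial subfunction number and a lower bound beyond Ne\v{c}iporuk's
for nondeterministic branching programs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
The \emph{partial subfunction number} of a Boolean function, with respect to a
set $B$ of its variables, is the least number of subfunctions on $B$ that can
remain when all but a $2^{-\beta}$ fraction of the satisfying assignments are
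deleted. We show that for some natural functions of $n$ variables it is
$2^{\Omega(n)}$ even when $\beta$ is proportional to $|B|$.

From this we derive a lower bound of $\Omega(n^{3/2}/\sqrt{\log n})$ on the size
of nondeterministic branching programs (NBPs) verifying that a given polynomial
takes given values at given points. The programs are acyclic, as usual, and are
otherwise unrestricted. The best previous bound for an explicit function was
$\Omega(n^{3/2}/\log n)$. It comes from Ne\v{c}iporuk's method of 1966 and is
the most that this method can give. Our bound extends to one-sided approximations:
accepting just a $2^{-r}$ fraction of the satisfying assignments, and nothing else,
requires size $\Omega(n^{3/2}/\sqrt{r+\log n})$.

For some functions the gain is polynomial. We prove an $\Omega(n^{5/4})$ lower
bound for the determinant over $\FF_2$, and the same bound for a function having a
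parity branching program of size $n$. Up to a logarithmic factor, these two bounds
hold even for programs with cycles.

The obstacle to improving Ne\v{c}iporuk's bound is that $m$ edges testing variables
of $B$ really can produce $2^{\Omega(m^2)}$ subfunctions. We get around it by
deleting connections between these edges at random, at a rate that depends on how
far apart the edges are in the topological order. Every path survives with probability
exactly $2^{-\beta}$, while only about $m^2/\beta$ connections remain.
\end{abstract}

\section{Introduction}
Let $F$ be a Boolean function, viewed as the set of its satisfying assignments,
and let $B$ be a set of its variables. Each way of fixing the variables outside $B$
leaves a \emph{subfunction} on $B$. Suppose that we may delete satisfying
assignments of $F$ as long as a $2^{-\beta}$ fraction of them survives.
The smallest number of distinct non-empty subfunctions that can be reached in this
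way is the \emph{partial subfunction number} $\ps_\beta(F,B)$.

For $\beta=0$ this is the ordinary number of subfunctions, on which Ne\v{c}iporuk's
method \cite{Nec66} is based. Pudl\'ak \cite{Pud87} applied the method to
nondeterministic branching programs (NBPs). It gives a size lower bound of
$\Omega(n^{3/2}/\log n)$ for explicit functions of $n$ variables, such as element
distinctness; see \cite{Razb91,Juk12}. Beame, Grosshans, McKenzie and Segoufin
\cite{BGMS16} proved that no application of the method gives more.
Much stronger bounds are known when a path may read each variable only once or a few
times \cite{BRS93,Razgon17}. For unrestricted NBPs, to the best of our knowledge,
Ne\v{c}iporuk's bound has not been improved for any explicit function.

We show that the number of subfunctions can be very stable under deletion.
Our main example is the polynomial-time computable function $\EVAL$. Its input is a
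polynomial $p$ over a finite field and a list of pairs $(a_i,c_i)$, and it is true if
$p(a_i)=c_i$ for all $i$. If $B$ consists of the variables encoding some of the pairs,
then $\ps_\beta(\EVAL,B)=2^{\Omega(n)}$ for $\beta$ as large as $|B|/4-1$.
NBPs with few tests of $B$ have no such stability, and this leads to the following results.

\begin{itemize}
\item Every NBP for $\EVAL$ has size $\Omega(n^{3/2}/\sqrt{\log n})$.
More generally, if $F\subseteq\EVAL$ and $|\EVAL|/|F|\leq 2^r$, where $r\leq n/20$, then
every NBP for $F$ has size $\Omega(n^{3/2}/\sqrt{r+\log n})$ (Theorem \ref{mainbound}).
At the ratio $2^{\sqrt n}$ considered by Razgon \cite{Razgon17} for read-once
programs, this is $\Omega(n^{5/4})$, whereas plain counting of subfunctions gives a
linear bound.
\item Every NBP deciding whether a matrix over $\FF_2$ with $n$ entries is singular,
or whether it is non-singular, has size $\Omega(n^{5/4})$ (Theorem \ref{detbound}).
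We are not aware of an earlier bound of the form $n^{1+\varepsilon}$ for these functions.
\item A polynomial of degree three that has a \emph{parity} branching program of
size $n$ requires NBPs of size $\Omega(n^{5/4})$ (Theorem \ref{detbound}).
Ne\v{c}iporuk's method cannot give such a separation, because it yields the same bound
for both models \cite{KW93,BGMS16}.
\end{itemize}

Let us describe the approach by comparing it with Ne\v{c}iporuk's.
Suppose that $m$ edges of an NBP test variables of $B$. Once the other variables are
fixed, the subfunction is determined by which of these edges can be reached from which.
Call such an ordered pair of edges a \emph{link}. There are about $m^2$ possible links,
so $m^2$ is at least about the logarithm of the number of subfunctions.
This estimate is tight, but it uses only one property of the program.
We use two more. First, acceptance is witnessed by a single path, so deleting links
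never creates a wrong acceptance. Second, a path moves forward in a topological order,
so the lengths of its links add up to exactly $m+1$. We therefore keep a link of length
$\delta$ with probability $2^{-\beta\delta/(m+1)}$. Every path survives with probability
$2^{-\beta}$, however many links it has, and the expected number of kept links is
$O(m^2/\beta)$. Thus $m^2/\beta$, rather than $m^2$, has to be large.

The starting point of this work is Razgon's paper \cite{Razgon17}. It proves lower
bounds for read-once programs that persist under one-sided approximation, does so by
examining many cuts of the program at once, and asks whether this idea is useful for
less restricted programs. Here one-sided approximation serves as a tool for an
\emph{exact} lower bound, and a path is charged $\beta/(m+1)$ bits for each of $m+1$ cuts.
Keeping a random part of a data structure and counting the queries that can still be
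answered is the \emph{cell sampling} technique of Siegel \cite{Siegel04} and of
Panigrahy, Talwar and Wieder \cite{PTW10}. Larsen \cite{Larsen12} applied it to
polynomial evaluation, and Natarajan Ramamoorthy and Rashtchian \cite{NR20} to bilinear
forms. Our hard functions are modelled on these two problems.
Cell sampling needs each query to read few cells, whereas a path of an NBP may use
$m+1$ links. The non-uniform sampling rate is what removes this requirement.

We should also say what is not proved. The improvement of the general record is by a
factor of $\sqrt{\log n}$, and this is the limit of our method
(see the end of Section \ref{sec:lowerbound}). The improvement uses acyclicity, which is
part of the standard definition of NBPs \cite{Juk12}. For graphs with cycles, known as
switching-and-rectifier networks, we replace sampling by an argument in the style of
Kleitman and Winston \cite{KW82}. It loses a logarithmic factor, so it preserves our
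polynomial gains but does not improve the record for that model. It would be interesting
to pass $n^{3/2}/\log n$ for such networks, and for parity branching programs, where it
is also still the best bound \cite{Volk26}.

Section \ref{sec:prelim} fixes the notation. Section \ref{sec:psn} defines the partial
subfunction number and bounds it from below for two functions. Section
\ref{sec:lowerbound} bounds it from above for small NBPs and deduces the lower bounds.
The appendix deals with cycles.

\section{Preliminaries} \label{sec:prelim}

{\bf Assignments and subfunctions.}
Logarithms are to base $2$. We write $Var(F)$ for the set of variables of a Boolean
function $F$. We identify $F$ with the set of its satisfying assignments, so that $|F|$
is their number. Let $B\subseteq Var(F)$. An assignment to $Var(F)\setminus B$ is called
an \emph{outer assignment}. For an outer assignment $S$, the \emph{subfunction} $F|_S$ is
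the set of assignments $A$ to $B$ with $S\cup A\in F$.
We denote by $\sub(F,B)$ the number of distinct non-empty subfunctions.
For a set ${\bf S}$ of outer assignments, we put
\[
F[{\bf S}]=\{S\cup A \mid S\in{\bf S},\ A\in F|_S\}.
\]

{\bf One-sided approximations.}
Let $F$ be non-empty. A \emph{$\rho$-approximation} of $F$ is a function
$F'\subseteq F$ with $|F'|\geq|F|/\rho$.

\begin{definition}[{\bf Networks and branching programs}]
A \emph{network} is a directed multigraph with two distinguished vertices, the source and
the sink. Some of its edges, called \emph{contacts}, are labelled with literals.
The network \emph{computes} the set of those assignments for which some source-sink path
has all its labels true. Its \emph{size} is the number of contacts.

A \emph{nondeterministic branching program} (NBP) is an acyclic network.
A \emph{parity branching program} is defined like an NBP, except that it accepts an
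assignment when the number of such paths is odd.
\end{definition}

A variable may occur on a path any number of times, and unlabelled edges are free.
In another common definition, each vertex tests one variable and may have several
outgoing edges for each answer. Such a vertex can be simulated with two contacts, so our
bounds also apply to the number of vertices of acyclic programs of that kind.

{\bf Links and chains.}
Let $Z$ be a network computing $F$ and let $B\subseteq Var(F)$.
Let $e_1,\dots,e_m$ be the \emph{$B$-contacts} of $Z$, that is, the contacts labelled with
literals of variables in $B$. If $Z$ is acyclic, we number them according to a topological
order of their tails. Their indices then increase along every path.
It is convenient to call the source the head of $e_0$ and the sink the tail of $e_{m+1}$.

A \emph{link} is a pair $(i,j)$ with $0\leq i\leq m$ and $1\leq j\leq m+1$.
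For an outer assignment $S$, let $\Gamma_S$ be the set of links $(i,j)$ for which there is
a path, possibly empty, from the head of $e_i$ to the tail of $e_j$ that has no
$B$-contacts and has all its labels true under $S$.
If $Z$ is acyclic, then $i<j$ for every $(i,j)\in\Gamma_S$.

Let $\Gamma$ be any set of links. A \emph{chain} in $\Gamma$ is a sequence
$0=i_0,i_1,\dots,i_s=m+1$ whose consecutive pairs all belong to $\Gamma$.
An assignment $A$ to $B$ \emph{follows} this chain if it satisfies the labels of
$e_{i_1},\dots,e_{i_{s-1}}$. We denote by $L(\Gamma)$ the set of assignments that follow
some chain in $\Gamma$. Note that the map $L$ does not depend on an outer assignment.

\begin{proposition} \label{links}
Let $S$ be an outer assignment. Then $F|_S=L(\Gamma_S)$, and
$L(\Gamma)\subseteq F|_S$ for every $\Gamma\subseteq\Gamma_S$.
\end{proposition}

{\bf Proof.}
Take a source-sink path whose labels are true under $S\cup A$. Cutting it at its
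$B$-contacts gives a chain in $\Gamma_S$ followed by $A$.
Conversely, suppose that $A$ follows a chain in some $\Gamma\subseteq\Gamma_S$.
The contacts of the chain and the paths witnessing its links form a source-sink walk whose
labels are true under $S\cup A$. This walk contains a source-sink path.
$\blacksquare$

\section{Partial subfunction number} \label{sec:psn}

\begin{definition}[{\bf Partial subfunction number}]
Let $F$ be a non-empty Boolean function, $B\subseteq Var(F)$ and $\beta\geq0$.
The \emph{partial subfunction number} $\ps_\beta(F,B)$ is the minimum of $\sub(F',B)$
over all $2^\beta$-approximations $F'$ of $F$.
\end{definition}

This section has two main results, Theorems \ref{evalps} and \ref{bilps}.
Each gives a function whose partial subfunction number is exponential in the number of
variables while $\beta$ is proportional to $|B|$. Branching programs play no role in them.
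We first record some properties of the definition.

\begin{proposition} \label{basic}
\begin{enumerate}
\item $\ps_0(F,B)=\sub(F,B)$, and $\ps_\beta(F,B)$ does not increase with $\beta$.
\item If $F'$ is a $2^r$-approximation of $F$, then
$\ps_\beta(F',B)\geq\ps_{\beta+r}(F,B)$.
\item $\ps_\beta(F,B)$ depends only on $\beta$ and on the list of non-empty subfunctions
$F|_S$, taken with multiplicities.
\end{enumerate}
\end{proposition}

{\bf Proof.}
The first statement is clear. The second holds because a $2^\beta$-approximation of $F'$
is a $2^{\beta+r}$-approximation of $F$. For the third, choosing a subset of $F$ amounts to
choosing a subset of each entry of the list.
$\blacksquare$

{\bf The function $\EVAL_\ell$.}
Let $\ell\geq1$, $d=2^\ell$ and $q=d^2$. Encode the elements of $\FF_q$ by strings of $2\ell$
bits, using the lexicographically first irreducible polynomial of degree $2\ell$ over $\FF_2$.
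The input of $\EVAL_\ell$ consists of the $d$ coefficients of a polynomial $p$ over $\FF_q$ of
degree less than $d$, and of $d$ pairs $(a_1,c_1),\dots,(a_d,c_d)\in\FF_q^2$.
The function is true if $p(a_i)=c_i$ for all $i$.

The number of variables is $n=6\ell d$, and the function is computable in time polynomial
in $n$. Each polynomial occurs in exactly $q^d$ satisfying assignments, so
$|\EVAL_\ell|=q^{2d}$.

\begin{theorem} \label{evalps}
Let $1\leq t\leq d$ and let $B$ be the set of variables encoding some $t$ of the pairs. Then
$\ps_{\ell t-1}(\EVAL_\ell,B)\geq2^{\ell d}$.
\end{theorem}

{\bf Proof.}
Let $F'\subseteq\EVAL_\ell$ and $|F'|\geq2\cdot2^{-\ell t}q^{2d}$.
An outer assignment $S$ specifies a polynomial $p_S$ and $d-t$ pairs.
The subfunction $F'|_S$ is a set of $t$-tuples of points on the graph of $p_S$.
Call a set of $t$-tuples \emph{rich} if at least $d$ distinct points occur in its tuples,
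and \emph{poor} otherwise.

A poor subfunction has fewer than $d^t$ elements. A subfunction can be non-empty only if the
$d-t$ pairs in $S$ lie on the graph of $p_S$, which holds for $q^{2d-t}$ outer assignments.
So poor subfunctions account for at most $q^{2d-t}d^t=2^{-\ell t}q^{2d}$ elements of $F'$.
The rich ones therefore account for at least $2^{-\ell t}q^{2d}$ elements.

If $F'|_S$ is rich, it exhibits $d$ distinct points on the graph of $p_S$, and these
determine $p_S$. Hence at most $\sub(F',B)$ polynomials occur in outer assignments with rich
subfunctions. Each of them occurs in at most $q^d$ elements of $F'$. It follows that
\[
\sub(F',B)\geq2^{-\ell t}q^d=2^{2\ell d-\ell t}\geq2^{\ell d}.
\]
$\blacksquare$

{\bf The function $\BIL_h$.}
The input of $\BIL_h$ consists of an $h\times h$ matrix $E$ and two column vectors $x,y$ of
length $h$, all over $\FF_2$. The function is true if $E$ is invertible and $x^TEy=1$.
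The fraction of invertible matrices is $\prod_{i=1}^h(1-2^{-i})>1/4$, and for each of them
there are $(2^h-1)2^{h-1}\geq2^{2h-2}$ suitable pairs $(x,y)$. Thus
\begin{equation} \label{bilsize}
|\BIL_h|\geq2^{h^2+2h-4}.
\end{equation}

In the next lemma, linear algebra takes the place of interpolation.

\begin{lemma} \label{span}
Let $0\leq g<h-1$ and let $H\subseteq\FF_2^h\times\FF_2^h$ with $|H|\geq2^{2h-g}$.
Then at most $2^{h^2-(h-g-1)^2}$ matrices $E$ satisfy $x^TEy=1$ for all $(x,y)\in H$.
\end{lemma}

{\bf Proof.}
Put $H_x=\{y\mid(x,y)\in H\}$ and call $x$ \emph{heavy} if $|H_x|\geq2^{h-g-1}$.
The vectors that are not heavy account for fewer than $2^{2h-g-1}$ elements of $H$.
As $|H_x|\leq2^h$ for all $x$, there are at least $2^{h-g-1}$ heavy vectors.

Let $w=\lceil h-g-1\rceil$. Any set of at least $2^{h-g-1}$ vectors contains $w$ linearly
independent ones. Choose independent heavy vectors $x_1,\dots,x_w$ and, for each $i$,
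independent vectors $y_{i,1},\dots,y_{i,w}\in H_{x_i}$.
As $E$ varies, the row vectors $x_1^TE,\dots,x_w^TE$ take all possible combinations of values.
Consequently, so do the $w^2$ products $x_i^TEy_{i,j}$. These products are linear in $E$, so
exactly $2^{h^2-w^2}$ matrices make all of them equal to $1$.
$\blacksquare$

\begin{theorem} \label{bilps}
Let $h\geq24$ and let $B$ be the set of variables of $x$ and $y$. Then
$\log\ps_{h/4}(\BIL_h,B)\geq h^2/5$.
\end{theorem}

{\bf Proof.}
Let $F'$ be a $2^{h/4}$-approximation of $\BIL_h$ and put $g=h/4+5$.
By \eqref{bilsize}, $|F'|\geq2\cdot2^{h^2+2h-g}$.
The outer assignments are the matrices $E$. Call $E$ \emph{rich} if $F'|_E$ has at least
$2^{2h-g}$ elements. The other matrices account for at most $2^{h^2+2h-g}$ elements of $F'$.
A single matrix accounts for at most $2^{2h}$ elements, so at least $2^{h^2-g}$ matrices are rich.

By Lemma \ref{span}, at most $2^{h^2-(h-g-1)^2}$ rich matrices have the same subfunction.
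Since $h\geq24$, we have $h-g-1\geq h/2$ and $g\leq h/2$. Therefore
\[
\log\sub(F',B)\geq(h-g-1)^2-g\geq h^2/4-h/2\geq h^2/5.
\]
$\blacksquare$

\section{Lower bounds for unrestricted branching programs} \label{sec:lowerbound}
Our main result is the following.

\begin{theorem} \label{mainbound}
There is a constant $c>0$ such that the following holds for all sufficiently large $\ell$.
Let $n$ be the number of variables of $\EVAL_\ell$, let $0\leq r\leq n/20$, and let $F$ be a
$2^r$-approximation of $\EVAL_\ell$. Then every NBP computing $F$ has size at least
\[
\frac{c\,n^{3/2}}{\sqrt{r+\log n}}.
\]
In particular, every NBP computing $\EVAL_\ell$ has size $\Omega(n^{3/2}/\sqrt{\log n})$.
\end{theorem}

When $\ell$ grows by one, $n$ grows by a factor of at most $4$. So padding with dummy variables
gives a language in P for which the last bound holds at all sufficiently large input lengths.

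We split the pairs of $\EVAL_\ell$ into groups whose size depends on $r$. Let
\begin{equation} \label{deft}
t=\lceil(2r+8)/\ell\rceil,\qquad\mbox{so that}\qquad 2r+8\leq\ell t<2r+8+\ell.
\end{equation}
For $n\geq120$ we have $2r+8\leq n/6=\ell d$, and hence $1\leq t\leq d$.
Fix $\lfloor d/t\rfloor\geq d/(2t)$ disjoint groups of $t$ pairs. The set of variables of a
group is called a \emph{block}. The blocks are disjoint, so the size of a program is at least the
sum, over all blocks $B$, of the number of its $B$-contacts.

To show where the gain comes from, we first run Ne\v{c}iporuk's argument on these blocks.

\begin{proposition} \label{plain}
Under the assumptions of Theorem \ref{mainbound}, every NBP computing $F$ has size
$\Omega(n^{3/2}/(r+\log n))$.
\end{proposition}

{\bf Proof.}
Let $B$ be a block and let $m$ be the number of $B$-contacts. There are $(m+1)^2$ links, so
$\sub(F,B)\leq2^{(m+1)^2}$ by Proposition \ref{links}.
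As $r\leq\ell t-1$, Theorem \ref{evalps} gives $\sub(F,B)\geq2^{\ell d}$.
Hence $m=\Omega(\sqrt n)$. The number of blocks is at least $d/(2t)=\Omega(n/(r+\log n))$.
$\blacksquare$

The upper bound on $\sub(F,B)$ used here cannot be improved beyond a constant factor in the
exponent. To see this, let $|B|=2b$. Take a complete decision tree on the first $b$ variables,
rooted at the source, and one on the other $b$ variables, with its edges reversed and its root
at the sink. Join each leaf of the first tree to each leaf of the second by a contact labelled
with a new variable. Then $m<2^{b+2}$, and every non-empty function on $B$ is a subfunction.

However, in this example each assignment to $B$ depends on just one of the links that vary with
the outer assignment. Deleting all but a $2^{-\beta}$ fraction of these links shortens the
description of a subfunction by a factor of $2^{\beta}$, at the price of passing to a
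$2^\beta$-approximation. A program can resist such deletions by putting many links on each path,
but then most of them are short, and there are few short links.
The next theorem makes this trade-off precise.

\begin{theorem} \label{sampling}
Let $Z$ be an NBP computing $F$, let $B\subseteq Var(F)$, and let $m$ be the number of
$B$-contacts of $Z$. Let ${\bf S}$ be a set of outer assignments such that $F[{\bf S}]$ is
non-empty. Then, for every $\beta>0$,
\[
\log\ps_{\beta+1}(F[{\bf S}],B)\leq\frac{3(m+1)^2}{\beta}+\beta+1.
\]
\end{theorem}

{\bf Proof.}
Denote the right-hand side by $D$. Form a random set $R$ of links by including each link $(i,j)$
with $i<j$, independently of the others, with probability
\[
\pi_{i,j}=2^{-\beta(j-i)/(m+1)}.
\]
Define
\[
F_R=\{S\cup A\mid S\in{\bf S},\ A\in L(\Gamma_S\cap R)\}.
\]
By Proposition \ref{links}, $F_R\subseteq F[{\bf S}]$. Every non-empty subfunction of $F_R$ has
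the form $L(\Gamma)$ with $\Gamma\subseteq R$, so
\begin{equation} \label{fewsub}
\sub(F_R,B)\leq2^{|R|}.
\end{equation}
Let $X=|F_R|/|F[{\bf S}]|$, a random variable with values in $[0,1]$.

\begin{claim} \label{survive}
$\mathbb{E}[X]\geq2^{-\beta}$.
\end{claim}

{\bf Proof.}
Let $S\cup A\in F[{\bf S}]$ and fix a chain $i_0,\dots,i_s$ in $\Gamma_S$ followed by $A$.
Since $Z$ is acyclic, $0=i_0<i_1<\dots<i_s=m+1$. In particular, the links of the chain are
distinct. The probability that all of them belong to $R$ is
\[
\prod_{a=1}^s2^{-\beta(i_a-i_{a-1})/(m+1)}=2^{-\beta}.
\]
When this happens, $S\cup A\in F_R$. The claim follows by linearity of expectation.
$\square$

\begin{claim} \label{small}
$\Pr[\,|R|>D\,]\leq2^{-\beta-1}$.
\end{claim}

{\bf Proof.}
Using $2^z-1\geq z\ln2$, we obtain
\[
\sum_{i<j}\pi_{i,j}\leq(m+1)\sum_{\delta\geq1}2^{-\beta\delta/(m+1)}
=\frac{m+1}{2^{\beta/(m+1)}-1}\leq\frac{(m+1)^2}{\beta\ln2}.
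\]
Since $(\ln2)^2>1/3$, it follows that
\[
\mathbb{E}\bigl[2^{|R|}\bigr]=\prod_{i<j}(1+\pi_{i,j})
\leq\exp\Bigl(\frac{(m+1)^2}{\beta\ln2}\Bigr)\leq2^{3(m+1)^2/\beta}.
\]
Now apply Markov's inequality to $2^{|R|}$.
$\square$

As $X\leq1$, Claim \ref{small} shows that the outcomes with $|R|>D$ contribute at most
$2^{-\beta-1}$ to $\mathbb{E}[X]$. By Claim \ref{survive}, the other outcomes contribute at least
$2^{-\beta-1}$. So there is a set $R$ with $|R|\leq D$ and $X\geq2^{-\beta-1}$.
For this $R$, the function $F_R$ is a $2^{\beta+1}$-approximation of $F[{\bf S}]$, and
\eqref{fewsub} completes the proof.
$\blacksquare$

{\bf Proof of Theorem \ref{mainbound}.}
Let $Z$ be an NBP computing $F$, let $B$ be a block, and let $m$ be the number of $B$-contacts.
Put $\beta=\ell t/4$. By \eqref{deft}, $r\leq\ell t/2-4$, and so $r+\beta+1\leq\ell t-1$.
Proposition \ref{basic} and Theorem \ref{evalps} give
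\[
\ps_{\beta+1}(F,B)\geq\ps_{r+\beta+1}(\EVAL_\ell,B)\geq2^{\ell d}.
\]
Apply Theorem \ref{sampling} with ${\bf S}$ the set of all outer assignments. We get
\[
\ell d\leq\frac{3(m+1)^2}{\beta}+\beta+1.
\]
Since $t\leq d$ and $\ell d\geq4$, we have $\beta+1\leq\ell d/2$. Therefore
\[
(m+1)^2\geq\frac{\beta\ell d}{6}=\frac{\ell^2td}{24}.
\]
For sufficiently large $\ell$, this implies $m\geq\ell\sqrt{td}/10$.
Summing over the blocks, the size of $Z$ is at least
\[
\frac{d}{2t}\cdot\frac{\ell\sqrt{td}}{10}=\frac{(\ell d)^{3/2}}{20\sqrt{\ell t}}.
\]
Finally, $\ell d=n/6$ and $\ell t<2r+8+\ell=O(r+\log n)$.
$\blacksquare$

The gain over plain counting is a factor of about $\sqrt\beta$. It is therefore polynomial for
functions whose natural blocks are large. In that situation we can also afford to lose a
logarithmic factor, and the following version of Theorem \ref{sampling} allows cycles at this price.

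\begin{theorem} \label{cyclic}
Let $Z$ be a network computing $F$. Let $B$, $m$ and ${\bf S}$ be as in Theorem \ref{sampling},
and put $M=m+2$. Then, for every $\beta\geq2\log M$,
\[
\log\ps_\beta(F[{\bf S}],B)\leq\frac{8M^2\log^2M}{\beta}+\beta.
\]
\end{theorem}

We defer its proof to Appendix \ref{sec:cyclic}.

{\bf The functions $\DET_k$ and $\TRI_h$.}
The function $\DET_k$ is the determinant of a $k\times k$ matrix over $\FF_2$. It has $n=k^2$
variables. The input of $\TRI_h$ consists of an $h\times h$ matrix $E$ and of vectors
$x^1,\dots,x^h,y^1,\dots,y^h$ of length $h$, all over $\FF_2$. It has $n=3h^2$ variables, and
\[
\TRI_h=(x^1+\dots+x^h)^T\,E\,(y^1+\dots+y^h).
\]
The device of replacing an argument by a sum of several copies is due to Andreev \cite{And87}.

\begin{theorem} \label{detbound}
Each of the functions $\DET_k$, $\neg\DET_k$ and $\TRI_h$ requires NBPs of size $\Omega(n^{5/4})$
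and networks of size $\Omega(n^{5/4}/\log n)$, where $n$ is its number of variables.
On the other hand, $\TRI_h$ has a parity branching program of size $n$.
\end{theorem}

{\bf Proof.}
For the upper bound, take the source, the sink, and vertices $u_1,\dots,u_h$ and $v_1,\dots,v_h$.
For all $a$ and $b$, add $h$ parallel contacts from the source to $u_a$ labelled with
$x^1_a,\dots,x^h_a$, a contact from $u_a$ to $v_b$ labelled with $E_{a,b}$, and $h$ parallel
contacts from $v_b$ to the sink labelled with $y^1_b,\dots,y^h_b$.
Each variable labels one contact, and the number of true paths is equal to $\TRI_h$ modulo $2$.

For the lower bounds, let $F$ be one of the three functions. In the case of the determinant, put
$h=k-1$, so that $h=\Theta(\sqrt n)$ in all cases. We define sets $B_1,\dots,B_h$ of variables, with
each variable in at most two of them, and corresponding sets ${\bf S}_1,\dots,{\bf S}_h$ of outer
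assignments.

If $F=\TRI_h$, let $B_i$ consist of the variables of $x^i$ and $y^i$. Let ${\bf S}_i$ consist of the
outer assignments in which $E$ is invertible and $x^j=y^j=0$ for all $j\neq i$. The subfunction of
such an assignment is $(x^i)^TEy^i$.

If $F$ is $\DET_k$ or $\neg\DET_k$, let $B_i$ consist of the off-diagonal entries in row $i$ and in
column $i$. Write them as vectors $x^T$ and $y$, respectively. Let $z$ be the entry $(i,i)$ and let $N$
be the matrix obtained by deleting row $i$ and column $i$. If $N$ is invertible then, by the Schur
complement formula over $\FF_2$, the determinant equals $z+x^TN^{-1}y$. Let ${\bf S}_i$ consist of the
outer assignments in which $N$ is invertible, with $z=0$ if $F=\DET_k$ and $z=1$ if $F=\neg\DET_k$.
The subfunction of such an assignment is $x^TN^{-1}y$, and $N^{-1}$ runs through all invertible
matrices.

In every case, $F[{\bf S}_i]$ has the same list of non-empty subfunctions as $\BIL_h$.
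By Proposition \ref{basic} and Theorem \ref{bilps}, for $h\geq24$,
\begin{equation} \label{largeps}
\log\ps_{h/4}(F[{\bf S}_i],B_i)\geq h^2/5.
\end{equation}
Let $Z$ compute $F$ and let $m_i$ be the number of its $B_i$-contacts. The size of $Z$ is at least
$(m_1+\dots+m_h)/2$.

Suppose that $Z$ is an NBP. Theorem \ref{sampling} with $\beta=h/4-1$, together with \eqref{largeps},
gives
\[
(m_i+1)^2\geq\frac13\Bigl(\frac h4-1\Bigr)\Bigl(\frac{h^2}5-\frac h4\Bigr)=\Omega(h^3).
\]
Hence the size of $Z$ is $\Omega(h^{5/2})=\Omega(n^{5/4})$.

Suppose now that $Z$ is an arbitrary network, and put $M=m_i+2$. If $M\leq h^2$ and $h$ is sufficiently
large, then $h/4\geq2\log M$. Theorem \ref{cyclic} with $\beta=h/4$, together with \eqref{largeps}, then
gives $M=\Omega(h^{3/2}/\log h)$. This bound is trivial if $M>h^2$. Hence the size of $Z$ is
$\Omega(h^{5/2}/\log h)=\Omega(n^{5/4}/\log n)$.
$\blacksquare$

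{\bf The limit of the method.}
Let $F$ have $n$ variables and let $|B|=b$. Then $\log\ps_\beta(F,B)\leq\min(n,2^b)$.
Also, $\ps_\beta(F,B)=1$ for $\beta\geq b$, since we can keep only the most frequent assignment to $B$.
So the number of $B$-contacts that Theorem \ref{sampling} can guarantee is
$O(\sqrt{b\cdot\min(n,2^b)})=O(b\sqrt{n/\log n})$. Over disjoint blocks, this adds up to
$O(n^{3/2}/\sqrt{\log n})$. Thus $\EVAL_\ell$ attains the best bound that can be proved in this way.

\appendix
\section{Proof of Theorem \ref{cyclic}} \label{sec:cyclic}
When cycles are present, there is no topological order in which to measure links.
We use instead the fact that a shortest chain has no shortcuts. Each element of such a chain that has
many outgoing links excludes many contacts from the rest of the chain, so there can be only a few
such elements. This is a directed variant of the argument of Kleitman and Winston \cite{KW82} for
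counting independent sets.

Recall that $M=m+2$. Since $(m+1)^2+1\leq M^2$, a list of at most $K$ links can be written as a word of
length $K$ over an alphabet of size $M^2$, by padding it with a blank symbol. So there are at most
$M^{2K}$ such lists.

\begin{lemma} \label{container}
For every set $\Gamma$ of links and every integer $\tau\geq1$, there is $\Gamma'\subseteq\Gamma$ with
$|\Gamma'|\leq M^2/\tau+\tau$ and $|L(\Gamma')|\geq M^{-2\tau}|L(\Gamma)|$.
\end{lemma}

We first derive the theorem from this lemma.

{\bf Proof of Theorem \ref{cyclic}.}
Let $\tau=\lfloor\beta/(2\log M)\rfloor$. Then $\tau\geq1$ and
$\beta/(4\log M)\leq\tau\leq\beta/(2\log M)$. For each $S\in{\bf S}$, let $\Gamma'_S\subseteq\Gamma_S$
be given by Lemma \ref{container}, and put
\[
F'=\{S\cup A\mid S\in{\bf S},\ A\in L(\Gamma'_S)\}.
\]
By Proposition \ref{links}, $F'\subseteq F[{\bf S}]$ and
$|F'|\geq M^{-2\tau}|F[{\bf S}]|\geq2^{-\beta}|F[{\bf S}]|$.
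Each non-empty subfunction of $F'$ is determined by a list of at most $M^2/\tau+\tau$ links. Therefore
\[
\log\sub(F',B)\leq2\Bigl(\frac{M^2}{\tau}+\tau\Bigr)\log M\leq\frac{8M^2\log^2M}{\beta}+\beta.
\]
$\blacksquare$

{\bf Proof of Lemma \ref{container}.}
We may assume that $L(\Gamma)$ is non-empty. Put $N(i)=\{j\mid(i,j)\in\Gamma\}$.
For each $A\in L(\Gamma)$, fix a shortest chain $i_0,\dots,i_s$ in $\Gamma$ followed by $A$. Then
\begin{equation} \label{noshortcut}
i_b\notin N(i_a)\qquad\mbox{whenever }b\geq a+2,
\end{equation}
since otherwise $A$ would follow a shorter chain.

We process the chain as follows. Start with $C=\{1,\dots,m+1\}$ and perform steps $a=0,\dots,s-1$.
Step $a$ is \emph{wide} if $|N(i_a)\cap C|>M/\tau$. In a wide step, we write down the link
$(i_a,i_{a+1})$ and remove $N(i_a)$ from $C$. In any other step, we do nothing.
The list of links written down is the \emph{record} of $A$.

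By \eqref{noshortcut} and induction on $a$, all of $i_{a+1},\dots,i_s$ belong to $C$ at the start of
step $a$. Each wide step removes more than $M/\tau$ elements from $C$, so there are fewer than $\tau$
wide steps. Hence there are at most $M^{2\tau}$ records, and some record $W$ is shared by at least
$M^{-2\tau}|L(\Gamma)|$ assignments.

Together with $\Gamma$, the record $W$ determines the successive values
$C_0\supseteq C_1\supseteq\cdots$ taken by $C$. Let $\Gamma'$ consist of the links of $W$ and of all
links $(i,j)$ such that, for some index $u$,
\[
j\in N(i)\cap C_u\qquad\mbox{and}\qquad|N(i)\cap C_u|\leq M/\tau.
\]
For a fixed $i$, the sets $N(i)\cap C_u$ are nested, so at most $M/\tau$ links of the second kind start
at $i$. Thus $|\Gamma'|\leq M^2/\tau+\tau$.

Finally, let $A$ have record $W$ and consider step $a$ of its chain. If the step is wide, then
$(i_a,i_{a+1})$ occurs in $W$. Otherwise, the current value $C_u$ of $C$ satisfies
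$|N(i_a)\cap C_u|\leq M/\tau$ and $i_{a+1}\in N(i_a)\cap C_u$. In both cases
$(i_a,i_{a+1})\in\Gamma'$. Hence $A\in L(\Gamma')$.
$\blacksquare$

\end{document}
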